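\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\dis}{\mathrm{d}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\title[Infinite ideal polyhedra and convex hulls]{Infinite ideal polyhedra and convex hulls in hyperbolic 3-space: prescribing the bending}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rivin described the dihedral angles of finite ideal polyhedra in hyperbolic 3-space by linear inequalities, and asked what happens with infinitely many vertices. We study this question for the convex hull of an arbitrary compact set $X\subset\Sph$. We give necessary and sufficient conditions for a bounded measured lamination on $\Sph\setminus X$ to become the bending measure of a uniformly non-degenerate convex hull after a quasi-M\"obius deformation of $X$. The main conditions are Rivin's inequalities, imposed uniformly at all scales, on curves that may cross $X$ at a cost of $\pi$ per crossing. This characterizes the angles of uniformly non-degenerate infinite ideal polyhedra with arbitrary limit set, with no bound on degrees and no lower bound on exterior angles. When $X$ is a circle, it gives a universal version of the Bonahon--Otal existence theorem: we determine exactly which strongly filling pairs of laminations are the bending laminations of a quasicircle, a problem left open by Merlin and Schlenker. The main tool is a Ring lemma for cross-ratios.

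\medskip
\noindent\textbf{Mathematics Subject Classification (2020):} 52B10, 52C26, 51M10, 57K32, 30L10.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\setcounter{thm}{-1}
Which data can be prescribed on the boundary of a convex body is one of the oldest questions in geometry. For ideal polyhedra in $\HH^3$ the dihedral angles are natural data, and Rivin \cite{Rivin} settled Steiner's problem on inscribed polyhedra by describing them. For a set $S$ of vertices of a graph with edge weights $\theta$, let $\partial S$ be the \emph{cut} formed by the edges leaving $S$, and let $\theta(\partial S)$ be its total weight.

\begin{thm}[Rivin]\label{riv}
Let $\Gamma$ be a finite simple $3$-connected plane graph with weights $\theta\in(0,\pi)^E$. Then $\Gamma$ is the $1$-skeleton of a convex ideal polyhedron with exterior dihedral angles $\theta$ if and only if
\begin{enumerate}
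\item[$(C_1)$] $\theta(\partial S)=2\pi$ whenever $S$ is a single vertex;
\item[$(C_2)$] $\theta(\partial S)>2\pi$ whenever $S$ and its complement have at least two vertices each.
\end{enumerate}
\end{thm}

Rivin proposed extending this theorem to infinite ideal polyhedra (\textbf{IIP} for short). Ge, Yu and Zhou \cite{GYZ} treated one-ended, locally finite cell decompositions whose exterior angles are bounded away from $0$. They proved an existence theorem under $(C_1)$ and $(C_2)$. For bounded degree, and under the uniform condition $(C_2^+)$ that the infimum in $(C_2)$ exceeds $2\pi$, they obtained polyhedra whose vertices accumulate on a point or on a circle.

In general the vertices of an IIP accumulate on a complicated set, and its angles may be arbitrarily small. The natural setting is therefore the convex hull $\CH(Y)$ of a compact set $Y\subset\Sph=\mathbb C\cup\{\infty\}$. Its exterior dihedral angles are recorded by the \textbf{bending measure} $\beta_Y$, a measure on unordered pairs of distinct points of $Y$. Rivin's question becomes: \textbf{which measures are bending measures?} For limit sets of Kleinian groups this is the existence part of Thurston's bending problem. We answer the question, with no group action, for all convex hulls that degenerate at no scale.

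A \textbf{normalization} of a compact set $X$ is a M\"obius map $g$ with $\{0,1,\infty\}\subset g(X)$. A statement holds \emph{in the normalization $g$} if it holds after all data have been moved by $g$. A \textbf{neck} of $X$ is an open round annulus disjoint from $X$ with at least two points of $X$ on each side.

\begin{defn}
An infinite compact set $Y\subset\Sph$, or its convex hull, is \textbf{thick} if the necks of $Y$ have bounded moduli and no Hausdorff limit of normalized copies of $Y$ lies in a circle.
\end{defn}

Thus a thick hull has no long thin tubes other than its cusps, and it is nowhere almost flat. Examples of thick sets are $\mathbb Z[i]\cup\{\infty\}$, closed quasidisks, and the limit sets of convex cocompact groups that do not lie in a circle.

The weighted graph of Theorem \ref{riv} is replaced by a \textbf{bounded lamination} $\lambda$ spanning $X$. This is a measure on pairs of points of $X$ whose pairs are joined in $\Sph\setminus X$ by disjoint arcs of bounded geometry (Definition \ref{deflam}). Every quasiconformal image of a bending measure is of this kind. We write $\lambda(A,B)$ for the measure of the pairs with one point in $A$ and the other in $B$. Distances and balls in $\Sph$ refer to the chordal metric $\sigma$.

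\begin{thm}[Characterization of bending measures]\label{main}
Let $X\subset\Sph$ be an infinite compact set and let $\lambda$ be a bounded lamination spanning $X$. There is a quasi-M\"obius embedding $f:X\to\Sph$ such that $f(X)$ is thick and $\beta_{f(X)}=f_*\lambda$ if and only if the following conditions hold.
\begin{enumerate}
\item[$(R_1)$] The necks of $X$ have bounded moduli, and $\lambda(\{x\},X\setminus\{x\})=2\pi$ for every isolated point $x$.
\item[$(R_2)$] $\inf\lambda(A,B)>2\pi$, where the infimum is over all partitions of $X$ into compact sets $A,B$ with at least two points each.
\item[$(R_3)$] For every $c>0$ there is $\delta\in(0,c)$ with the following property in every normalization. Let $W$ be a union of $k\in\{1,2\}$ open balls of radius $\delta$ centered in $X$. If $X\setminus W$ is partitioned into compact sets $A,B$, each containing a point at distance at least $c$ from the centers, then
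\[
\lambda(A,B)+k\pi\ge2\pi+\delta .
\]
\item[$(R_4)$] For every $c>0$ there is $\delta>0$ such that, in every normalization, $\lambda(B(x,\delta),B(y,\delta))\le\pi-\delta$ for all $x,y\in X$ with $\sigma(x,y)\ge c$.
\end{enumerate}
\end{thm}

Conditions $(R_1)$, $(R_2)$ and $(R_4)$ correspond to $(C_1)$, $(C_2^+)$ and $\theta<\pi$. Condition $(R_3)$ is Rivin's inequality for curves that pass through $X$, each passage being counted as an angle $\pi$. For weighted graphs we obtain the following statement, where $(B_1)$ and $(B_2)$ are the two bounds in Definition \ref{deflam}.

\begin{thm}[Characterization of thick IIP]\label{iip}
Let $\Gamma$ be an infinite simple graph drawn in $\Sph$, and let $X$ be the closure of its vertex set. Assume that the vertices are isolated in $X$ and that the edges satisfy $(B_1)$. Let $\theta\in(0,\pi)^E$, and let $\lambda$ have an atom of mass $\theta(e)$ at the pair of ends of each edge $e$. Then the following are equivalent.
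\begin{enumerate}
\item Some quasi-M\"obius image of $X$ spans a thick IIP which is bent exactly along the edges of $\Gamma$, with exterior angles $\theta$.
\item $\lambda$ satisfies $(B_2)$ and $(R_1)$--$(R_4)$.
\end{enumerate}
In particular, the set of such $\theta$ is convex.
\end{thm}

Here $\Gamma$ may have uncountably many ends, its vertices and faces may have infinite degree, and $\inf\theta$ may be $0$.

\begin{rem}
No condition like $(R_3)$ appears in \cite{GYZ}, where every infinite path of the dual graph has infinite angle sum. Once small angles are allowed, some such condition is unavoidable, even without thickness. By Proposition \ref{strict}, if the vertices of a non-planar IIP accumulate at a single point, then every bi-infinite dual path that separates them has angle sum larger than $\pi$.
\end{rem}

We next specialize to $\mathbb S^1=\partial\HH^2$. Following Merlin and Schlenker \cite{MS}, two measured geodesic laminations $\lambda_\pm$ of $\HH^2$ \textbf{strongly fill} if $i(s,\lambda_+)+i(s,\lambda_-)$ tends to infinity uniformly with the length of the geodesic segment $s$. They realized every bounded strongly filling pair by a quasicircle in anti-de Sitter space, and noted that the hyperbolic analogue was unknown. It requires exactly one further condition on each lamination:
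\begin{enumerate}
\item[$(\Pi)$] There is $\delta>0$ such that every geodesic segment of length $\delta$ has transverse measure at most $\pi-\delta$.
\end{enumerate}

\begin{thm}[Existence of quasicircles]\label{circle}
For measured geodesic laminations $\lambda_\pm$ of $\HH^2$, the following are equivalent.
\begin{enumerate}
\item $\lambda_+$ and $\lambda_-$ strongly fill, and both satisfy $(\Pi)$.
\item There is a quasi-M\"obius embedding $f:\mathbb S^1\to\Sph$ with thick image such that the two boundary components of $\CH(f(\mathbb S^1))$ have bending laminations $f_*\lambda_+$ and $f_*\lambda_-$.
\end{enumerate}
Moreover, every quasi-M\"obius embedding that realizes a strongly filling pair has thick image. Hence a strongly filling pair is realizable if and only if both laminations satisfy $(\Pi)$.
\end{thm}

\begin{thm}[Existence of quasidisks]\label{disk}
A measured geodesic lamination $\lambda$ of $\HH^2$ satisfies $(\Pi)$ if and only if there is a quasi-M\"obius embedding $f:\mathbb S^1\to\Sph$ such that one side of $\CH(f(\mathbb S^1))$ has bending lamination $f_*\lambda$.
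\end{thm}

\begin{rem}
We do not address the uniqueness of $f$, nor the bending of hulls that are not thick. In particular, our results do not contain the rigidity theorems of \cite{GYZ} or its existence theorem for unbounded degree.
\end{rem}

For geometrically finite manifolds, the possible bending laminations were found by Bonahon--Otal \cite{BO} and Lecuire \cite{Lecuire}. Their disk, annulus and weight conditions are the models for $(R_2)$, the case $k=2$ of $(R_3)$, and $(R_4)$. The case $k=1$ resembles the condition of Bao--Bonahon \cite{BB} for hyperideal polyhedra. See also Baba--Ohshika \cite{BaO} for degenerate surface groups, and Dular--Schlenker \cite{DS} and Dular \cite{Dular} for uniqueness. Without a group, Bonsante--Danciger--Maloni--Schlenker \cite{BDMS} prescribed the induced metrics on the hull of a quasicircle, and Theorem \ref{disk} was known for laminations of small norm \cite{EMM}. For $\lambda=0$, Theorem \ref{main} makes all complementary components of $X$ round. Results of that kind are due to Bonk \cite{Bonk} and, with tangencies allowed, to Ntalampekos \cite{Nta}.

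As in \cite{GYZ,MS}, we approximate by finite polyhedra, and the difficulty is to prevent them from degenerating. The Ring lemma of \cite{GYZ} compares neighboring circles, whereas we need to control all cross-ratios. We use a length--area argument in the spirit of He--Schramm \cite{HS}, Schramm \cite{Schramm} and Bonk \cite{Bonk}. The idea of setting aside the few objects that cross a long annulus comes from \cite{Bonk}. When the angles are small, the face disks overlap with unbounded multiplicity. We therefore group the faces into almost flat pieces by a theorem of Klein, Plotkin and Rao \cite{KPR}. The pieces that cross a long annulus look like half-planes, and the possible positions of these half-planes correspond to $(R_2)$, $(R_3)$ and $(R_4)$.

The paper is organized as follows. Section \ref{S2} collects facts on bending measures and finite polyhedra. In Section \ref{S3} we study limits of convex hulls and prove that our conditions are necessary. Section \ref{S4} contains the Ring lemma, and Section \ref{S5} the proofs of the existence theorems. A finite construction is left to the Appendix.

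\section{Preliminary}\label{S2}
\subsection{Cross-ratios and bounded laminations}
A round annulus of modulus $M$ is a M\"obius image of $\{1<|z|<e^M\}$. The cross-ratio
\[
\tau(a,a';b,b')=\frac{\sigma(a,a')\,\sigma(b,b')}{\sigma(a,b)\,\sigma(a',b')}
\]
satisfies $\tau(0,1;\infty,z)=1/|1-z|$. So it is small exactly when a round annulus of large modulus separates $\{a,a'\}$ from $\{b,b'\}$.

An embedding $f$ is \textbf{quasi-M\"obius} if $\tau\circ f\le\omega\circ\tau$ for some homeomorphism $\omega$ of $[0,\infty)$. Its inverse is then quasi-M\"obius, and maps with a common $\omega$ that fix $0,1,\infty$ are uniformly equicontinuous \cite{Vaisala}. The reciprocal of a cross-ratio is a cross-ratio. Hence $f$ is quasi-M\"obius as soon as the conditions $\tau\to0$ and $\tau\circ f\to0$ are equivalent for sequences of quadruples.

\begin{defn}\label{deflam}
A \textbf{lamination} spanning $X$ is a Radon measure $\lambda$ on the unordered pairs of distinct points of $X$, together with an arc joining almost every pair, called its \emph{leaf}. The interiors of the leaves are disjoint from $X$ and from each other. The lamination is \textbf{bounded} if the following hold for some $K$.
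\begin{enumerate}
\item[$(B_1)$] After any M\"obius map sending the ends of a leaf to $0$ and $\infty$, every interior point $z$ of the leaf satisfies $|z|\le K|z-w|$ for all $w\in X$, and $|z|\le K|z'|$ for all $z'$ on the leaf between $z$ and $\infty$.
\item[$(B_2)$] $\lambda(D,D')\le K$ whenever $D,D'$ are the two sides of a round annulus of modulus $1$.
\end{enumerate}
\end{defn}

For a leaf with ends $x,y$, the first inequality in $(B_1)$ reads
\[
\sigma(z,x)\sigma(w,y)\le K\sigma(z,w)\sigma(x,y).
\]
Consequently, in every normalization and with $C=C(K)$,
\begin{equation}\label{cigar}
\sigma(z,x)\le C\sigma(x,y),\qquad \dist(z,X)\ge C^{-1}\min\{\sigma(z,x),\sigma(z,y)\}.
\end{equation}
For the first bound take $w\in\{0,\infty\}$ far from $y$. For the second, note that $\sigma(z,w)\le\sigma(z,y)/2$ implies $\sigma(w,y)\ge\sigma(z,y)/2$.

\subsection{Bending measures}
Let $Y$ be compact with at least three points. The boundary of $P=\CH(Y)$ consists of flat pieces and disjoint bending lines, and $\beta_Y$ is the transverse measure on these lines \cite{EM}. If $Y$ lies in a circle, we give mass $\pi$ to each boundary line of the planar set $P$. Let $a$ be the area measure on $\partial P$, counted twice if $P$ is planar. Let $m$ be the integral of arc length on the bending lines against $\beta_Y$. By the description of the equidistant surfaces in \cite{EM}, the points at distance in $(0,t]$ from $P$ whose nearest point in $P$ lies in $E$ have volume
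\begin{equation}\label{steiner}
a(E)\int_0^t\cosh^2s\,\dis s+m(E)\int_0^t\sinh s\cosh s\,\dis s .
\end{equation}
Convergence of measures is tested on continuous functions with compact support. The following facts are essentially standard.

\begin{lem}\label{bend}
\begin{enumerate}
\item If $Y_n\to Y$ in the Hausdorff metric, then $\beta_{Y_n}\to\beta_Y$.
\item If $y$ is isolated in $Y$, then $\beta_Y(\{y\},Y\setminus\{y\})=2\pi$. If necks of moduli tending to infinity divide $Y_n$ into $A_n$ and $B_n$, then $\beta_{Y_n}(A_n,B_n)\to2\pi$.
\item $\beta_Y$ is a bounded lamination spanning $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{steiner}, the $m$-measure of a ball is bounded in terms of its radius. Hence so is the $\beta_Y$-measure of the lines meeting a ball, which gives $(B_2)$.

(1) The nearest point retractions converge locally uniformly. So the measures \eqref{steiner} converge for each $t$, and $m_n\to m$. Any subsequential limit $\beta'$ of $\beta_{Y_n}$ is carried by lines in $\partial P$, and integrating arc length against it gives $m$. A line in $\partial P$ that meets a bending line coincides with it. Thus $\beta'$ is carried by the bending lines. As these are disjoint, $m$ determines $\beta'$, and $\beta'=\beta_Y$.

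(2) The first claim holds for finite sets, and follows in general from (1). For the second, send a point of $A_n$ to $0$, a point of $B_n$ to $\infty$, and then a point of $B_n$ of least absolute value to $1$. Then $A_n\to\{0\}$, and $0$ is isolated in every limit of $Y_n$. Apply (1).

(3) For each bending line choose a support plane through it. As leaf take the hyperbolic geodesic with the same ends in the disk that this plane cuts off. It satisfies $(B_1)$ with $K=1$. The leaves are disjoint, because the nearest point retraction maps each of them to its bending line.
\end{proof}

\subsection{Finite ideal polyhedra and their dual graphs}
Let $P$ be a finite convex ideal polyhedron. Since $P$ is a convex polytope in the Klein model, the vertices in any round disk span a connected subgraph.

Let $G$ be the dual graph, in which the edge $e$ has length $\theta(e)$. We use the same letter for an edge and its dual. A point $\xi$ of the metric graph $G$ represents a support plane of $P$ containing an edge, and $F_\xi$ denotes the face or edge along which this plane touches $P$. We add walks in $G$ modulo $2$. Every closed walk then gives a cut, and every cut is a disjoint union of cycles. By Theorem \ref{riv}, \emph{a non-empty cut has weight at least $2\pi$}.

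The \emph{total curvature} of a polygonal curve in $\HH^3$ is the sum of its exterior angles. Passing to an inscribed polygon does not increase it, because the angle sum of a triangle is at most $\pi$; see \cite{AB}. A geodesic of the surface $\partial P$ is a polygonal curve that turns by at most $\theta(e)$ where it crosses $e$. Part (2) of the next lemma is a version of the roof estimate of Bridgeman and Canary \cite{BC}.

\begin{lem}\label{paths}
Let $\xi,\xi'\in G$ and $\kappa<\pi$.
\begin{enumerate}
\item Suppose an embedded path of length at most $\kappa$ joins $\xi$ to $\xi'$, and let $q\in F_\xi$, $q'\in F_{\xi'}$. Then there is an arc from $q$ to $q'$ that lies in the faces and edges along the path and meets each of them. Its Hausdorff distance from $[q,q']$ is at most $D(\kappa)$, where $D(\kappa)\to0$ as $\kappa\to0$. If $\dis(q,q')\le1$, its diameter is at most $C(\kappa)\dis(q,q')$.
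\item If the planes $\xi,\xi'$ cross with exterior angle $\varphi$, then $\dis_G(\xi,\xi')\le\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Unfold the faces along the path to a convex ideal polygon and join $q$ to $q'$ by a segment. In $\HH^3$ this arc has total curvature at most $\kappa$. So $[q,q']$ is seen from each of its points under an angle at least $\pi-\kappa$. Both bounds follow by hyperbolic trigonometry, since the arc projects onto all of $[q,q']$.

(2) Send a common point of the two boundary circles to $\infty$. The finite vertices span a convex Euclidean polygon. The two circles become lines through two of its sides, with outer normals at angle $\varphi$. If $\infty$ is a vertex, the path around it has length $\varphi$. Otherwise turn a supporting half-plane of the polygon from one side to the other. While it pivots about a corner $y$, replace it by the largest disk without vertices that contains it and is tangent to it at $y$. This disk is a point of $G$, and sending $y$ to $\infty$ shows that it moves with unit speed. We get a path of length $\varphi$.
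\end{proof}

Let $o$ be the center of the Klein model and let $\nu_\xi$ be the Euclidean outer unit normal of the plane $\xi$. We call $\xi$ \emph{$s$-near} if $\dis(o,F_\xi)\le s$.

\begin{lem}\label{normals}
Fix $\kappa<\pi$. Let $\xi,\xi'$ be $s$-near, and suppose that $\dis_G(\xi,\xi')\le\kappa$ or $\angle(\nu_\xi,\nu_{\xi'})\le\kappa$. Then, as $s\to0$ and uniformly in $P$,
\[
\dis_G(\xi,\xi')=\angle(\nu_\xi,\nu_{\xi'})+o(1).
\]
The shortest path from $\xi$ to $\xi'$ consists of $O(s)$-near points, and the normal moves along it with speed $1+o(1)$.
\end{lem}
\begin{proof}
Suppose the angle is at most $\kappa$. The disks cut off by the planes are almost hemispheres, so they overlap. They do not cover $\Sph$. They are not properly nested, since each has two vertices on its boundary. So the planes coincide or cross, and Lemma \ref{paths}(2) gives $\dis_G\le\angle+o(1)$.

Suppose $\dis_G\le\kappa$. By Lemma \ref{paths}(1), the whole shortest path is $O(s)$-near. Rotation about a line at distance $O(s)$ from $o$ moves the normal with speed $1+O(s)$. Hence $\angle\le\dis_G+o(1)$. After a slight increase of $\kappa$, each hypothesis thus implies the other.
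\end{proof}

For $\kappa\le1/2$, a \textbf{$\kappa$-partition} is a partition of the vertices of $G$ into connected sets of $\dis_G$-diameter at most $\kappa$, called \textbf{pieces}. Cycles have length at least $2\pi$ and edges have length less than $\pi$. So each piece $V$ spans a tree, and all embedded paths of this tree have length at most $\kappa$. We also write $V$ for the union of its faces, and $\partial V$ for the set of edges joining it to other pieces.

Klein, Plotkin and Rao \cite{KPR} proved the following. From a finite planar graph with edge lengths $\theta(e)$ and costs $c_e\ge0$, one can delete edges of total cost at most $C\kappa^{-1}\sum\theta(e)c_e$ so that every remaining component has diameter at most $\kappa$ in the original metric. Here $C$ is absolute. (General lengths reduce to unit lengths by subdivision.) For $G$ this reads as follows.

\begin{lem}[\cite{KPR}]\label{kpr}
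For all costs $c_e\ge0$ and all $\kappa\le1/2$, there is a $\kappa$-partition with $\sum_V\sum_{e\in\partial V}c_e\le C\kappa^{-1}\sum_e\theta(e)c_e$.
\end{lem}

\section{Limit structures of convex hulls}\label{S3}
In this section we show that Rivin's inequalities remain strict in every non-planar limit, and deduce the necessity part of Theorem \ref{main}.

\subsection{Rivin's inequalities in the limit}
\begin{prop}\label{strict}
Let $Y_n\to Y$, where $Y$ does not lie in a circle, and let $c>0$. Let $W_n$ be a union of $k\in\{0,1,2\}$ balls with radii tending to $0$, and let $Y_n\setminus W_n$ be partitioned into compact sets $A_n,B_n$. If $k=0$, assume that both have diameter at least $c$. If $k\ge1$, assume that each contains a marked point at distance at least $c$ from the centers. Then
\[
\liminf_{n\to\infty}\beta_{Y_n}(A_n,B_n)>(2-k)\pi .
\]
\end{prop}
\begin{proof}
We pass to subsequences freely. By Lemma \ref{bend}(1), replacing $Y_n$ by a sufficiently dense finite subset increases $\beta_{Y_n}(A_n,B_n)$ by at most $1/n$. So we assume that $P_n=\CH(Y_n)$ is a finite polyhedron. We may also assume that the centers have distinct limits, since otherwise we merge the two balls and prove the stronger claim with $k=1$. We work in the closed Klein ball, where the convex spheres $\partial P_n$ converge to the boundary $\partial P$ of $P=\CH(Y)$.

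\emph{Step I: a separating loop.} Draw the cut $\partial A_n$ as a union of closed curves on $\partial P_n$. If $k=0$, we may assume that there is only one curve, since two of them have weight at least $4\pi$.

If $k\ge1$, slide each crossing with an edge from $A_n$ to $W_n$ to the end of that edge in $W_n$. The curves break into closed curves and arcs with ends in $W_n$, which cross only edges from $A_n$ to $B_n$. A closed curve has weight at least $2\pi$, so we may assume that there is none. An even number of arcs join different balls, and we pair these up. Closing up near the centers, we get loops made of one or two arcs. Their sum separates the marked points modulo $2$, and hence so does one of them.

In either case we have a loop $\gamma_n$ passing $k'\le k$ of the centers, with $k'=0$ only if $k=0$. Replace the closed curve, or each arc, by its geodesic representative in the cusped hyperbolic surface $\partial P_n\cap\HH^3$. This exists because of the separation property, it preserves that property, and it creates no additional crossings. Let $\ell_n$ be the total weight crossed by these geodesics. It suffices to show that $\liminf\ell_n>(2-k')\pi$. Let $L\subset\partial P$ be the Hausdorff limit of $\gamma_n$.

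\emph{Step II: $L$ does not lie on a line.} Inscribe in $\gamma_n$ polygons whose vertices converge to the $k'$ centers and to three non-collinear points of $L$. Count the exterior angle at an ideal vertex as $\pi$. The limit polygon has an inscribed triangle of area $\alpha>0$, so its total curvature is at least $2\pi+\alpha$. The centers contribute $k'\pi$, and the other exterior angles are limits of those of the inscribed polygons. Hence $\liminf\ell_n\ge(2-k')\pi+\alpha$.

\emph{Step III: $L$ lies on a line.} Then $L$ is a segment or a point, and does not separate $\partial P$. So the set $S_n$ of vertices on one side of $\gamma_n$ accumulates only at ideal endpoints of $L$. It contains a marked point, or has diameter at least $c$. Therefore $L$ has two ideal endpoints $u,u'$, we have $k'\le1$, and $S_n$ accumulates at each of the $2-k'$ endpoints that are not among the $k'$ centers.

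Let $u$ be such an endpoint. The part of $S_n$ near $u$ has a cut of weight at least $2\pi$. Every edge of this cut either ends near $u'$ or is crossed by $\gamma_n$. Taking arbitrarily small neighborhoods of $u$ and $u'$, we obtain from Lemma \ref{bend}(1) that
\[
\liminf\ell_n\ge(2-k')\bigl(2\pi-\beta_Y(\{u\},\{u'\})\bigr).
\]
The atom on the right is an exterior dihedral angle of $P$, or zero. It is less than $\pi$ because $P$ has interior.
\end{proof}

\subsection{Necessity of the conditions}
Suppose that the necks of $Y$ have bounded moduli, and partition $Y$ into compact sets $A,B$ with at least two points each. Send a point of $B$ to $\infty$, and then two points realizing the Euclidean diameter of $A$ to $0$ and $1$. The bound on necks gives a point of $B$ of bounded absolute value. Hence, with $c$ depending only on $Y$,
\begin{equation}\label{bothbig}
\diam A\ge c\ \text{ and }\ \diam B\ge c\quad\text{in some normalization.}
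\end{equation}

\begin{prop}\label{thick}
An infinite compact set $Y$ is thick if and only if $(Y,\beta_Y)$ satisfies $(R_1)$--$(R_4)$.
\end{prop}
\begin{proof}
Let $Y$ be thick. Lemma \ref{bend}(2) gives $(R_1)$. If $(R_2)$ or $(R_3)$ failed, a convergent sequence of normalized copies would contradict Proposition \ref{strict}; for $(R_2)$ we use \eqref{bothbig}. If $(R_4)$ failed, some limit of normalized copies would have an atom of mass at least $\pi$, and would lie in a circle.

Conversely, suppose that normalized copies $Y_n$ converge to a subset $Y'$ of $\mathbb R\cup\{\infty\}$. If $Y'$ is a proper subset, $\beta_{Y'}$ has an atom of mass $\pi$, and $(R_4)$ fails by Lemma \ref{bend}(1). If $Y'$ is the whole circle, then $\beta_{Y_n}\to0$. For any fixed small $\delta$, removing the $\delta$-balls about $0$ and $\infty$ splits $Y_n$ into a part near the positive axis and a part near the negative axis. So $(R_3)$ fails.
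\end{proof}

\begin{lem}\label{invariance}
Each of $(B_2)$ and $(R_1)$--$(R_4)$ is preserved by quasi-M\"obius embeddings of $X$.
\end{lem}
\begin{proof}
Normalize $X$ and $f(X)$ at corresponding triples. Then $f$ and $f^{-1}$ have a modulus of continuity independent of the triple, which proves the claim for $(R_3)$ and $(R_4)$. Condition $(R_2)$ and the second half of $(R_1)$ are topological. The sides $A,B$ of a long neck make all $\tau(a,a';b,b')$ with $a,a'\in A$ and $b,b'\in B$ small. This property is preserved, and is incompatible with \eqref{bothbig}. So the bound on necks is preserved.

Finally, $(B_2)$ holds if and only if, for each $c$, the pairs at distance at least $c$ have uniformly bounded measure in all normalizations. One direction follows by covering with small balls. For the other, let $D,D'$ as in $(B_2)$ both meet $X$, and send a point of each to $0$ and $\infty$ respectively. Then send to $1$ a point of $X\cap D$ of largest absolute value. If $X\cap D=\{0\}$, use instead a point of $X\setminus\{0\}$ such that $X\cap D'\subset\{|z|\ge1\}$ afterwards. In this normalization $X\cap D$ and $X\cap D'$ are a definite distance apart.
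\end{proof}

Proposition \ref{thick} and Lemma \ref{invariance} prove the ``only if'' part of Theorem \ref{main}.

\section{A Ring lemma for cross-ratios}\label{S4}
In this section $\lambda$ is a bounded lamination spanning $X$ that satisfies $(R_1)$--$(R_4)$. Constants $C$ depend only on $(X,\lambda)$ and never on the normalization. By $(R_4)$, all atoms of $\lambda$ have mass at most $\pi-\delta_0$ for some $\delta_0\in(0,1)$.

\subsection{The approximating polyhedra}
Fix a \emph{base} normalization and a small $\epsilon>0$. Let $\{x_i\}$ be a maximal $\epsilon$-separated subset of $X$ containing $0,1,\infty$. Consider the convex cells
\[
Q_i=\{z:\sigma(z,x_i)\le2\epsilon,\ \sigma(z,x_i)\le\sigma(z,x_j)\text{ for all }j\},
\]
and choose a Borel partition of $X$ into sets $X_i\subset Q_i$. We define a weighted plane multigraph $H$ with vertices $x_i$, together with certain simple paths $\pi_{ij}$ in it.

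If $Q_i$ and $Q_j$ share a side, join $x_i$ to $x_j$ through its midpoint by a \emph{heavy} edge of weight $3\pi$. If $\sigma(x_i,x_j)<3\epsilon$, the segment between these points lies in the interior of $\bigcup Q_l$. The cells along a slight perturbation of it give a path $\pi_{ij}$ of heavy edges.

If $\sigma(x_i,x_j)\ge3\epsilon$ and $\lambda(X_i,X_j)>0$, choose one leaf from $X_i$ to $X_j$, and prolong it inside $Q_i$ and $Q_j$ to the centers. Perturb these finitely many arcs into general position, keeping them simple and disjoint outside the interior of $\bigcup Q_l$. The cells visited by such an arc form a walk from $x_i$ to $x_j$. Erase its loops to get $\pi_{ij}$. A step of $\pi_{ij}$ across a common side is a heavy edge. Any other step follows a subarc outside the cells. We prolong this subarc radially to the two centers and make it an edge of $H$ of weight $\lambda(X_i,X_j)$.

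By \eqref{cigar}, every vertex of $\pi_{ij}$ is within $C\epsilon$ of $x_i$ or $x_j$. So $\pi_{ij}$ has at most $C$ edges.

Now let $g$ be any normalization. We have $\sigma(gx,gy)^2=|g'(x)||g'(y)|\sigma(x,y)^2$, with spherical derivatives. When $\epsilon$ is small, depending on $g$, the factor $|g'|$ varies by at most a factor $2$ on each ball of radius $\sqrt\epsilon$. Together with \eqref{cigar} and $(B_1)$, this gives the following properties \emph{in the normalization $g$}, where $\mu=\mu(g,\epsilon)\to0$ as $\epsilon\to0$.
\begin{enumerate}
\item[$(P_1)$] $\diam\pi_{ij}\le C\sigma(x_i,x_j)$. If $\pi_{ij}$ comes from a leaf, then $\sigma(x_i,x_j)\le C\sigma(x,y)$ for all $x\in X_i$ and $y\in X_j$.
\item[$(P_2)$] $\dist(w,\pi_{ij})\ge C^{-1}\min\{\sigma(w,x_i),\sigma(w,x_j)\}-\mu$ for all $w\in X$.
\item[$(P_3)$] Every vertex of $\pi_{ij}$ is within $\mu$ of $x_i$ or $x_j$, and $\diam X_i\le\mu$. If $\sigma(x_i,x_j)\ge C\mu$, exactly one edge of $\pi_{ij}$ passes between these two groups of vertices, and its weight is $\lambda(X_i,X_j)$.
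\end{enumerate}
The uniqueness in $(P_3)$ holds because, by the second inequality in $(B_1)$, a leaf that has come close to its final end cannot return close to its initial end.

\begin{lem}\label{transfer}
Let $S$ be a set of vertices of $H$ and let $Z\subset X$ be compact. Consider the paths $\pi_{ij}$ for which $X_i$ and $X_j$ both meet $Z$, and suppose that their edges in $\partial S$ have total weight $m<3\pi$. Then $A=Z\cap\bigcup_{x_i\in S}X_i$ and $B=Z\setminus A$ are compact, and $\lambda(A,B)\le m$.
\end{lem}
\begin{proof}
Let $X_i$ meet $A$ and $X_j$ meet $B$. If $\pi_{ij}$ is defined, it has an edge in $\partial S$, and this edge is not heavy. So $\sigma(x_i,x_j)\ge3\epsilon$ in the base normalization, which shows that $\dist(A,B)>0$. Moreover, each such pair with $\lambda(X_i,X_j)>0$ contributes an edge of its own, of that weight, to $m$.
\end{proof}

Take $Z=X$. By $(R_1)$ and $(R_2)$, every non-trivial cut of $H$ has weight at least $2\pi$. Equality is possible only if one side is a single vertex $x_i$ and $X_i$ is an isolated point. We call such a vertex \emph{tight}. The paths starting at a tight vertex already account for the weight $2\pi$, so no other path visits it. Hence two tight vertices are joined by at most one edge, whose weight is an atom of $\lambda$. Each isolated point of $X$ is a tight vertex once $\epsilon$ is small enough.

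By Lemma \ref{wheels} in the Appendix, we can split edges of $H$ into parallel copies and replace each non-tight vertex by a \emph{wheel}, so that the result is the weighted $1$-skeleton of a finite ideal polyhedron $P_\epsilon$. It has the following properties.
\begin{enumerate}
\item[$(P_4)$] The rim edges of the wheels have weight larger than $1$, and all other edges have weight at most $\pi-\delta_0$. A cut that splits the vertices of a wheel has weight at least $2\pi-\epsilon$ inside that wheel.
\end{enumerate}

We shall compare two pictures of the same graph. One is the polyhedron $P_\epsilon$, whose vertices are points $y\in\Sph$. The other is the \emph{drawing}, in which each wheel is collapsed to its point $x_i$ and parallel copies run very close to the original edge. We write $p(y)\in X$ for the \emph{position} of $y$ in the drawing. We write $r_e$ and $r_V$ for the diameters of an edge and of a piece in the drawing, measured in the normalization at hand.

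\subsection{Area estimates}
The pieces satisfy the same estimate in both pictures.

\begin{lem}\label{area1}
For every finite ideal polyhedron $P$, every $\kappa$-partition and every $o\in\HH^3$,
\[
\sum_e\theta(e)e^{-2\dis(o,e)}\le4\pi,\qquad \sum_Ve^{-2\dis(o,V)}\le C\Bigl(1+\sum_V\sum_{e\in\partial V}e^{-2\dis(o,e)}\Bigr).
\]
\end{lem}
\begin{proof}
Distinct outer normal rays of $P$ end at distinct points of $\Sph$. The visual area element seen from the foot $q$ of a ray pulls back to the area element $\dis A$ on a face, and to angle times length on an edge. The visual metric from $o$ is at least $e^{-\dis(o,q)}$ times the one from $q$. Therefore
\[
\int_{\partial P}e^{-2\dis(o,q)}\dis A+\sum_e\theta(e)\int_ee^{-2\dis(o,q)}\dis s\le4\pi .
\]
The integral over $e$ is at least $e^{-2\dis(o,e)}$, which gives the first bound. Next let $q$ be a point of $V$ nearest to $o$. Either $V$ contains an intrinsic unit disk about $q$, or an edge of $\partial V$ passes within distance $1$ of $q$. Summing over $V$ gives the second bound.
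\end{proof}

\begin{lem}\label{area2}
Fix a normalization. If $\epsilon$ is small enough, then for every $\kappa$-partition of the dual graph of $P_\epsilon$,
\[
\sum_e\theta(e)r_e^2\le C,\qquad\sum_Vr_V^2\le C\Bigl(1+\sum_V\sum_{e\in\partial V}r_e^2\Bigr).
\]
\end{lem}
\begin{proof}
\emph{The first bound.} At most $C$ heavy edges leave $x_i$, and they satisfy $r_e^2\le C\area(Q_i)$. By $(P_1)$, the other edges contribute at most $C\int\sigma(x,y)^2\dis\lambda$. Apply \eqref{cigar} at a point of the leaf equidistant from $x$ and $y$. It gives a ball of radius $\sigma(x,y)/C$ all of whose points $u$ satisfy
\[
C^{-1}\dist(u,X)\le\sigma(x,y)\le C\dist(u,X),\qquad\sigma(u,x)\le C\dist(u,X).
\]
For fixed $u$, the pairs satisfying these inequalities have measure at most $C$, by $(B_2)$ and a covering by boundedly many small balls. Fubini's theorem gives $\int\sigma^2\dis\lambda\le C$.

\emph{The second bound.} By $(P_4)$, no rim edge is interior to a piece. So a piece either lies in a wheel, in which case $r_V=0$, or consists of faces of the drawing. In the latter case glue these faces along the tree $V$. We get a closed disk $\widetilde V$ with all its vertices on the boundary, and a map $\widetilde V\to\Sph$. This map is injective on the interior, and the images of the interior and of the boundary are disjoint. We measure distances through it.

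Let $\rho$ be the largest distance from a point of $\widetilde V$ to the image of its boundary, and put $m=\rho+\max_{e\in\partial V}r_e$. The image of $\widetilde V$ has area at least $\rho^2/C$, and different pieces have disjoint interiors. So it suffices to prove that $r:=r_V\le Cm$.

Suppose that $r/m$ is large. Choose vertices $q,q'$ of $\widetilde V$ with $\sigma(q,q')\ge r/2$. They divide the boundary of $\widetilde V$ into two arcs. The points of $\widetilde V$ at distance $\sigma(q,q')/2$ from $q$ separate $q$ from $q'$, so they contain a continuum meeting both arcs. Every point of it is joined in $\widetilde V$ to the boundary by a path of length less than $2m$. By connectedness, some point is joined in this way to both arcs. Continuing along boundary edges, we get a path in $\widetilde V$ of diameter at most $6m$ between vertices $x,x'$ on different arcs. Both $q$ and $q'$ lie outside $B(x,r/8)$.

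Join $q$ to $q'$ by an arc through the interior of $\widetilde V$ that crosses edges of total weight at most $\kappa$. Close it up in $\Sph\setminus B(x,r/8)$. This closed curve divides the vertices of $H$ into two classes modulo $2$, with $q,q'$ assigned arbitrarily. It crosses the short path an odd number of times, so $x$ and $x'$ are distinct and lie in different classes. The edges of $H$ inside $B(x,r/10)$ that join the two classes have total weight at most $\kappa$.

Pass to the normalization sending $x,x',q$ to $0,1,\infty$, and let $Z=X\setminus B(\infty,\delta)$, where $\delta$ is given by $(R_3)$ for $c=1$. In the original normalization $Z\subset B(x,Cm)$, because $\sigma(x,x')\le6m$ and $r/m$ is large. If $z\in X_i\cap Z$, then $\sigma(z,x_i)\le C\sigma(z,x)$, since $x_i$ is a nearest center to $z$ in the base normalization. By $(P_1)$, all paths considered in Lemma \ref{transfer} therefore lie in $B(x,Cm)\subset B(x,r/10)$. That lemma partitions $Z$ into compact sets $A\ni x$ and $B\ni x'$ with $\lambda(A,B)\le\kappa<\pi$. This contradicts $(R_3)$ with $k=1$.
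\end{proof}

\subsection{The Ring lemma}
\begin{lem}[Ring lemma for cross-ratios]\label{ring}
For every $c>0$ there is $M$ with the following property. Fix a normalization, and let $\epsilon$ be small enough, depending on it and on $c$. If vertices $a,a',b,b'$ of $P_\epsilon$ satisfy
\[
\sigma(p(a),p(a'))\ge c,\qquad\sigma(p(b),p(b'))\ge c
\]
in this normalization, then no round annulus of modulus $M$ separates $\{a,a'\}$ from $\{b,b'\}$.
\end{lem}
\begin{proof}
Suppose not. Then there are counterexamples with $M\to\infty$, in which $\epsilon$ is so small that Lemma \ref{area2} applies and $\epsilon,\mu\to0$. The symbol $o(1)$ refers to this sequence, and we pass to subsequences freely. Move $P_\epsilon$ in the upper half-space so that $|a|,|a'|\le1$ and $|b|,|b'|\ge e^M$. Let $o_t$ be the point at height $e^t$ above $0$.

\emph{Step I: cheap cuts are trivial.} We claim the following for $k\in\{1,2\}$.
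\begin{enumerate}
\item[$(*)$] Suppose that a cut of $P_\epsilon$ has weight at most $(2-k)\pi+o(1)$, apart from edges drawn inside $k$ balls of radius $o(1)$ centered in $X$. Then all vertices on one of its sides have positions within $o(1)$ of the centers.
\end{enumerate}
Otherwise both sides have a position at distance at least some $c'>0$ from the centers. Take $\delta$ from $(R_3)$ for $c'$, and let $Z$ be $X$ minus the $\delta$-balls about the centers. By $(P_4)$, no wheel outside the small balls is split. So the cut defines a set of vertices of $H$, where those inside the small balls are assigned arbitrarily. By $(P_2)$, the paths considered in Lemma \ref{transfer} avoid the small balls. That lemma gives $\lambda(A,B)\le(2-k)\pi+o(1)$, contradicting $(R_3)$.

In particular, a cut as in $(*)$ with $k=1$ cannot separate $\{a,a'\}$ from $\{b,b'\}$.

\emph{Step II: a good level.} Apply Lemma \ref{kpr} with
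\[
\kappa=M^{-1/10},\qquad c_e=r_e^2+\frac1M\int_0^Me^{-2\dis(o_t,e)}\dis t .
\]
By Lemmas \ref{area1} and \ref{area2},
\[
\sum_Vr_V^2\le C/\kappa,\qquad\sum_V\int_0^Me^{-2\dis(o_t,V)}\dis t\le CM/\kappa .
\]
Let $I_V$ be the smallest interval containing $\log|y|$ for all vertices $y$ of $V$, and let $w_V$ be the length of $I_V\cap[0,M]$. Suppose $w_V>0$. If $t$ is within $1$ of $I_V\cap[0,M]$, the two extreme vertices of $V$ have visual distance at least $\min\{1,w_V\}/C$ from $o_t$. By Lemma \ref{paths}(1), $V$ comes within $D(\kappa)$ of every point of the line joining them. So $e^{-\dis(o_t,V)}\ge\min\{1,w_V\}/C$ for a set of $t\in[0,M]$ of length at least $\max\{1,w_V\}$. Hence
\[
\sum_V\min\{w_V,w_V^2\}\le CM/\kappa .
\]
Call $V$ \emph{long} if $w_V\ge\sqrt M$, and \emph{short} otherwise. There are at most $CM^{3/5}$ long pieces. By the Cauchy--Schwarz inequality,
\[
\int_0^M\sum_{V\text{ short},\ t\in I_V}r_V\,\dis t=\sum_{V\text{ short}}r_Vw_V\le CM^{3/4}/\kappa=o(M).
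\]
Put $T=M^{1/10}$. We can therefore choose $t\in[T,M-T]$, different from all $\log|y|$, at which the integrand is $o(1)$ and which is at distance at least $T$ from the ends of $I_V$ for every long $V$. Rescale so that $t=0$, and write $o=o_0$. Then
\begin{equation}\label{shortsum}
\sum_{V\text{ short},\ 0\in I_V}r_V=o(1).
\end{equation}
A long piece $V$ with $0\in I_V$ has vertices in both disks $\{|y|\le e^{-T}\}$ and $\{|y|\ge e^T\}$. By Lemma \ref{paths}(1) it has a face $F_V$ that is $o(1)$-near to $o$.

\emph{Step III: splitting the level cycle.} Call an edge \emph{remote} if both its ends lie in the same one of these two disks. The vertices $a,a'$ are joined by a path of remote edges, and so are $b,b'$. So a closed walk in the dual graph $G$ without remote edges separates neither pair. We call such a walk \emph{odd} if it separates $\{a,a'\}$ from $\{b,b'\}$. If a sum of such walks is odd, then one of them is odd.

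The cut $\partial\{y:|y|<1\}$ has connected sides, so it is an odd cycle $\gamma$. Every piece that it visits satisfies $0\in I_V$. If all these pieces are short, $\gamma$ is drawn in a ball of radius $o(1)$ by \eqref{shortsum}, contrary to Step I. So $\gamma$ visits a long piece.

Let $F$ be a face of $\gamma$ in a long piece $V$. The path from $F$ to $F_V$ in $V$ has no remote edge. Indeed, both faces meet the convex set of points of Euclidean norm at least $1/2$. By Lemma \ref{paths}(1), every edge of the path comes within $D(\kappa)$ of this set. The same holds for the set of points of norm at most $2$.

Cut $\gamma$ at each visit to a long piece $V$, and insert a detour to $F_V$. This writes $\gamma$, modulo $2$, as a cyclic sequence of \emph{steps} without remote edges. A step goes from some $F_V$ to some $F_{V'}$. It consists of a path in $V$, a middle part, and a path in $V'$, and the two outer paths have length at most $\kappa=o(1)$. There are two kinds of middle part.
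\begin{enumerate}[(i)]
\item A \emph{jump}: a path all of whose interior faces lie in short pieces and which has at least one such face, or a single rim edge. By \eqref{shortsum}, a jump is drawn inside a ball of radius $o(1)$ centered in $X$.
\item A single edge of weight at most $\pi-\delta_0$.
\end{enumerate}

Use the Klein model centered at $o$, with poles $0$ and $\infty$. Let $\Sigma$ be the Hausdorff limit of the set of normals of the faces $F_V$. Every vertex $y$ satisfies $\langle y,\nu_{F_V}\rangle\le o(1)$, and both poles are limits of vertices. So $\Sigma$ lies in the equator. We rule out each possible shape of $\Sigma$.

\emph{Step IV: $\Sigma$ lies in no closed half of the equator.} Then the inequalities $\langle y,\nu_{F_V}\rangle\le o(1)$ force all vertices to tend to the poles. By Lemma \ref{bend}(2), $\gamma$ has weight $2\pi+o(1)$. If $\gamma$ splits a wheel, its weight outside that wheel is $o(1)$ by $(P_4)$, contrary to Step I. Otherwise $\gamma$ is a cut of $H$, and Lemma \ref{transfer} with $Z=X$ contradicts $(R_2)$.

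\emph{Step V: $\Sigma$ lies in a closed half of the equator and is not an antipodal pair.} Let $\nu$ be the midpoint of the shortest arc containing $\Sigma$. It lies on an arc of length less than $\pi$ with ends in $\Sigma$, possibly a single point. By Lemma \ref{normals}, the shortest path between two corresponding faces contains an $o(1)$-near point $\xi\in G$ with $\nu_\xi\to\nu$. By the same lemma, $\xi$ is joined to every $F_V$ by a path of length at most $\pi/2+o(1)$ without remote edges.

Close up every step through $\xi$ by these paths. The resulting closed walks add up to $\gamma$, so one of them is odd. A walk of kind (ii) has length at most $2\pi-\delta_0+o(1)$, so its cut is empty. A walk of kind (i) has weight at most $\pi+o(1)$ apart from its jump, so it is not odd by Step I. This is a contradiction.

\emph{Step VI: $\Sigma$ is an antipodal pair.} The faces $F_V$ fall into two classes, each of $\dis_G$-diameter $o(1)$ by Lemma \ref{normals}. Choose one face $F_\pm$ in each class. The same lemma gives
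\begin{equation}\label{far}
\dis_G(F_+,F_-)\ge\pi-o(1).
\end{equation}
Prolong each step at both ends to $F_+$ or $F_-$ by shortest paths, which have length $o(1)$ and no remote edges. A step of kind (ii) becomes closed, by \eqref{far}, and its cut is empty. A step of kind (i) that becomes closed is not odd, by Step I. The other steps join $F_+$ to $F_-$. They are even in number, and we pair them up.

We obtain an odd closed walk $J_1+J_2+R$. Here $R$ has weight $o(1)$, the jump $J_i$ is drawn within $o(1)$ of a point $w_i\in X$, and the two ends of $J_1$ are within $\dis_G$-distance $o(1)$ of $F_+$ and $F_-$.

By $(*)$ with $k=2$, one side $S$ of this cut has all its positions within $o(1)$ of $\{w_1,w_2\}$. Since $S$ contains $a,a'$ or $b,b'$, we have $\sigma(w_1,w_2)\ge c/2$. Write $S=S_1\sqcup S_2$ accordingly, and let $E_{12}$ be the set of edges from $S_1$ to $S_2$. By $(P_3)$ and $(R_4)$, $E_{12}$ has weight at most $\pi-\delta_1$, where $\delta_1>0$ depends only on $c$.

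Outside $R\cup E_{12}$, the cut $\partial S_1$ coincides with $J_1$. Indeed, an edge of $\partial S_1\setminus E_{12}$ lies in $\partial S$ and has an end near $w_1$, so it is not in $J_2$. Conversely, an edge of $J_1\setminus R$ lies in $\partial S$ and has both ends near $w_1$. Since $\partial S_1$ is a sum of cycles, the set $\partial S_1+J_1\subset R\cup E_{12}$ contains a path joining the ends of $J_1$. Hence $\dis_G(F_+,F_-)\le\pi-\delta_1+o(1)$, which contradicts \eqref{far}.
\end{proof}

\section{The existence of convex hulls with prescribed bending}\label{S5}
\subsection{Proof of the characterization theorem}
\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove sufficiency. Use the base normalization of $X$. Choose vertices of $P_\epsilon$ with positions $0,1,\infty$, and move $P_\epsilon$ so that they are the points $0,1,\infty$. Let $Y_\epsilon$ be its vertex set. Along a sequence $\epsilon\to0$, the sets $\{(p(y),y):y\in Y_\epsilon\}$ converge to a compact set $\mathcal R\subset X\times\Sph$. Its first projection is $X$, and its second projection is $Y=\lim Y_\epsilon$.

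\emph{Step I: the inverse map.} Suppose that $(x,y),(x',y)\in\mathcal R$ with $x\ne x'$. Then annuli of arbitrarily large modulus separate two vertices with positions near $x,x'$ from two of the vertices $0,1,\infty$. This contradicts Lemma \ref{ring}. So $\mathcal R=\{(h(y),y):y\in Y\}$ for a continuous surjection $h:Y\to X$.

For every $s>0$ there is $s'>0$ such that
\begin{equation}\label{oneway}
\tau\circ h\ge s\quad\Longrightarrow\quad\tau\ge s'
\end{equation}
on quadruples of $Y$ with distinct images. To see this, normalize $X$ so that the image quadruple is $(0,1;\infty,z)$. Then $|1-z|\le1/s$, so both pairs have diameter bounded below in terms of $s$. Apply Lemma \ref{ring}, in this fixed normalization, to vertices converging to the four points.

\emph{Step II: the converse estimate.} We show that $\tau\circ h\to0$ implies $\tau\to0$. Given a quadruple $(a,a';b,b')$ in such a sequence, move $X$ and $Y$ by M\"obius maps so that $a=h(a)=0$ and $b=h(b)=\infty$. Then $|h(b')|/|h(a')|\to\infty$. The necks of $X$ have bounded moduli. So there are $y_1=a',y_2,\dots,y_N=b'$ in $Y$ with $|h(y_{i+1})|\ge2|h(y_i)|$ and $N\to\infty$.

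For $i<j$, the number $|h(y_i)-h(y_j)|/|h(y_j)|$ and its reciprocal are cross-ratios, and both are at least $1/2$. By \eqref{oneway} with $s=1/2$,
\[
s'|y_j|\le|y_i-y_j|\le|y_j|/s' .
\]
Thus the $N$ points $y_i$ lie in $\{|y_1|/C\le|y|\le C|y_N|\}$ and are uniformly separated in the metric $|\dis y|/|y|$. It follows that $|b'|/|a'|\to\infty$, as claimed.

\emph{Step III: $h$ is injective.} If $x\in X$ is isolated, then for small $\epsilon$ exactly one vertex has its position near $x$. So $h^{-1}(x)$ is a point. Otherwise choose $y_n\in Y$ with $h(y_n)\to x$ and $h(y_n)\ne x$. Applying Step II to $y,y_n$ and two fixed points shows that $y_n\to y$ for every $y\in h^{-1}(x)$. Again $h^{-1}(x)$ is a point.

Therefore $f=h^{-1}$ is an embedding. It is quasi-M\"obius by \eqref{oneway} and Step II.

\emph{Step IV: the bending measure.} By $(P_3)$, the measures $p_*\beta_{Y_\epsilon}$ converge to $\lambda$ on the pairs of distinct points of $X$. Since $\mathcal R$ is the graph of $f$, we have $\max_{y\in Y_\epsilon}\sigma(y,f(p(y)))\to0$. Hence $\beta_{Y_\epsilon}\to f_*\lambda$, and Lemma \ref{bend}(1) gives $\beta_Y=f_*\lambda$. Finally, $Y$ is thick by Lemma \ref{invariance} and Proposition \ref{thick}.
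\end{proof}

\begin{proof}[Proof of Theorem \ref{iip}]
Condition $(B_2)$ is necessary by Lemmas \ref{bend}(3) and \ref{invariance}. When it holds, $\lambda$ is a bounded lamination and Theorem \ref{main} applies. Each of the conditions is preserved by a convex combination of two measures.
\end{proof}

\subsection{Quasidisks and quasicircles}
Let $\mathbb S^1=\mathbb R\cup\{\infty\}$. Geodesics of a complementary half-plane satisfy $(B_1)$. For a single geodesic lamination, $(\Pi)$ bounds the measure of unit segments, and so implies $(B_2)$.

Moreover, for a single lamination $(\Pi)$ is equivalent to $(R_4)$. Indeed, the leaves joining two $\delta$-balls at distance at least $c$ all cross one segment of length $O_c(\delta)$. Conversely, the leaves crossing a segment of length $\delta$ are disjoint. Seen from that segment, their ends are therefore within $O(\delta)$ of the ends of any one of them.

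\begin{proof}[Proof of Theorem \ref{disk}]
Let $X$ be the closed lower half-plane, and draw $\lambda$ in the upper one. Conditions $(R_1)$--$(R_3)$ are vacuous for small $\delta$. If $(\Pi)$ holds, Theorem \ref{main} gives an embedding of $X$, whose restriction to $\mathbb S^1$ is the required map.

Conversely, a quasi-M\"obius embedding of $\mathbb S^1$ extends to a quasiconformal map of $\Sph$, possibly orientation reversing, that sends the upper half-plane to the chosen side \cite{Tukia}. Then $f(X)$ is connected, and by equicontinuity every limit of its normalized copies is a closed topological disk. So $f(X)$ is thick, and $(R_4)$ holds by Proposition \ref{thick} and Lemma \ref{invariance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Let $X=\mathbb S^1$ and $\lambda=\lambda_++\lambda_-$, with $\lambda_\pm$ drawn in the two half-planes. Conditions $(R_1)$, $(R_2)$ and the case $k=1$ of $(R_3)$ are vacuous. Condition $(B_2)$ holds if $(\Pi)$ holds, and also if the pair is realized.

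\emph{Step I: given $(B_2)$, strong filling is equivalent to $(R_3)$.} In $(R_3)$ the sets $A,B$ are the two arcs of $X\setminus W$, and the centers are at least $c$ apart. After a change of normalization of bounded distortion, the centers are $0$ and $\infty$. So $(R_3)$ says that there are $u>1$ and $\delta>0$ with
\begin{equation}\label{box}
\lambda([-u,-1/u],[1/u,u])\ge\delta\quad\text{in every normalization.}
\end{equation}
These leaves cross the segment from $i/u$ to $iu$. Hence \eqref{box} gives measure at least $\delta$ to every segment of length $2\log u$, and the pair strongly fills.

Conversely, choose $L$ so that all segments of length $L$ have measure at least $2K+1$. Take the segment of length $L$ centered at $i$ on the imaginary axis. A leaf crossing it has ends $x<0<y$ with $e^{-L}\le|xy|\le e^L$. Let $u$ be large. If such a leaf is not counted in \eqref{box}, it joins $\{|z|\le1/u\}$ to $\{|z|\ge1\}$, or $\{|z|\le1\}$ to $\{|z|\ge u\}$. These leaves have measure at most $2K$ by $(B_2)$, so \eqref{box} holds.

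\emph{Step II: necessity.} If (2) holds, then $(R_3)$ and $(R_4)$ hold, and they give (1). Now let $f$ realize a strongly filling pair. Then $f(X)$ satisfies $(R_3)$. By equicontinuity, every limit of its normalized copies is a Jordan curve. By the proof of Proposition \ref{thick}, this curve is not a circle. So $f(X)$ is thick.

\emph{Step III: sufficiency.} Assume (1). Let $\sigma(x,y)\ge c$ and let $\delta$ be small. If both laminations had a leaf from $B(x,\delta)$ to $B(y,\delta)$, no leaf could join the two remaining arcs, contrary to $(R_3)$. So only one of them contributes to $(R_4)$, which then follows from $(\Pi)$.

Theorem \ref{main} gives $f$ with thick image. The bending laminations of its two sides pull back to laminations $\lambda'_\pm$ with $\lambda'_++\lambda'_-=\lambda_++\lambda_-$. It remains to match the summands.

Consider the graph whose vertices are the leaves of $\lambda$, two leaves being adjacent if they cross in $\HH^2$. By strong filling, every geodesic is crossed by a leaf. So no leaf belongs to both $\lambda_\pm$, or to both $\lambda'_\pm$, and each decomposition is a proper $2$-coloring of this graph.

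We claim that the graph is connected. Let $\mathcal C$ be a component. A geodesic crossing no leaf of $\mathcal C$ has all of $\mathcal C$ on one side. So if there is another component, the closed convex hull of $\mathcal C$ has a boundary geodesic. A leaf crossing this geodesic has ends of leaves of $\mathcal C$ on both sides, so it belongs to $\mathcal C$. This is impossible, since it leaves the hull.

The two colorings therefore agree up to exchanging the colors. Composing $f$ with a reflection if necessary, we get $\lambda'_\pm=\lambda_\pm$.
\end{proof}

\section{Appendix}
\subsection{Existence of the finite approximations}
A \emph{wheel} consists of a cycle, called the rim, and a hub joined to every rim vertex by a spoke. To replace a vertex of a plane graph by a wheel, we attach its edges, in their cyclic order, one to each rim vertex.

\begin{lem}\label{wheels}
Let $H$ be a finite loopless plane multigraph with positive weights and at least five vertices. Assume that every non-trivial cut has weight at least $2\pi$, with equality only if one side is a single vertex, which is then called tight. Assume also that two tight vertices are joined by at most one edge, of weight less than $\pi$.

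Then for all small $\eta>0$ one can split the edges at non-tight vertices into parallel copies, and replace these vertices by wheels, so that the resulting graph satisfies the hypotheses and the conditions of Theorem \ref{riv}. The copies and the spokes have weight $O(\eta)$, and the rim edges have weight $\pi-O(\eta)$. A cut that splits a wheel has weight at least $2\pi-O(\eta)$ inside it.
\end{lem}
\begin{proof}
The implied constants depend on $H$. Split each edge of weight $w$ at a non-tight vertex into $\lceil w/\eta\rceil$ equal copies, each of weight $\eta+O(\eta^2)$. A non-tight vertex $v$ of total weight $w_v$ now has degree $k_v=w_v/\eta+O(1)$. Replace it by a wheel, and put
\[
a_v=\frac{w_v+2\pi}{2k_v}.
\]
Give each rim edge the weight $\pi-a_v$. At the rim vertex where the outer edge $e$ is attached, give the spoke the weight
\[
2a_v-\theta(e)=2\pi\eta/w_v+O(\eta^2).
\]
For small $\eta$ this is at least $c_0\theta(e)$, with $c_0=c_0(H)\in(0,1)$. The new graph is simple, its weights lie in $(0,\pi)$, and every vertex has total weight $2\pi$. A cut that splits a wheel contains two rim edges or all spokes, which gives the last assertion.

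We check $(C_2)$ for a cut $\partial S$ with at least two vertices on each side. If no wheel is split, $(C_2)$ follows from the hypothesis on $H$. If two wheels are split, the weight is at least $4\pi-O(\eta)$. So suppose that only the wheel of $v$ is split, and that its hub is not in $S$. Let $j\ge1$ be the number of its rim vertices in $S$, and let $S'$ be the set of the other vertices of $H$ that lie in $S$.
\begin{enumerate}[(i)]
\item If $j=k_v$, the spokes contribute $2\pi$. Some other edge is cut as well, because $H$ is connected and the hub is not alone on its side.
\item If $j<k_v$ and $S'=\emptyset$, then $j\ge2$ and the weight is at least $2\pi-2a_v+2ja_v>2\pi$.
\item If $j<k_v$ and $S'\ne\emptyset$, the edges leaving $S'$ have weight at least $2\pi$. Each of them either is cut, or ends at a rim vertex whose spoke is cut. So the weight is at least $2\pi-2a_v+2\pi c_0>2\pi$.
\end{enumerate}

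Finally, suppose that deleting two vertices separates the graph into non-empty sets $S_1$ and $S_2$. Then $\theta(\partial S_1)+\theta(\partial S_2)\le4\pi$. By $(C_1)$ and $(C_2)$ both sets are single vertices, which is impossible with five or more vertices. So the graph is $3$-connected.
\end{proof}

\end{document}
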